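\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\subgp}[1]{\langle{#1}\rangle}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Freiman's $3k-4$ conjecture and zero divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite subset of a torsion-free group $G$. Freiman conjectured that $A$ lies in a progression with at most $2|A|-3$ terms if $|A^2|\le 3|A|-4$. We prove this, for sets of every size, provided that a certain skew group ring of $G$ has no zero divisors. Under the same hypothesis, $|A^2|\le 3|A|-3$ forces $A^{-1}A$ to generate $\Z$, $\Z^2$ or the Klein bottle group. The hypothesis holds for all unique product groups and for all torsion-free elementary amenable, virtually compact special and compact $3$-manifold groups. In general, it follows from Kaplansky's zero divisor conjecture over $\Z$.

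When the ring embeds in a division ring, we also show that two sets with
$$|B|\le |A|\quad\text{and}\quad |AB|\le |A|+2|B|-4$$
lie in cosets of one cyclic subgroup.
\end{abstract}

\maketitle

\section{Introduction}

For finite non-empty subsets $A,B$ of a group $G$, write
$$AB=\{ab : a\in A,\ b\in B\}\quad\text{and}\quad A^2=AA.$$

Very small products are caused by finite subgroups. In the abelian case this is Kneser's Theorem. Motivated by a question of Tao, Hamidoune \cite{hamidoune} proved a result of this kind in an arbitrary group, for the sets with $|A^{-1}A|\le 2|A|-2$. In a torsion-free group this range is empty, by Kemperman's inequality $|AB|\ge |A|+|B|-1$ \cite{kemperman}. In the next range, infinite cyclic subgroups should take the place of the finite ones. The model is Freiman's $3k-4$ Theorem for the integers \cite{freiman}, and Freiman proposed the following extension, recorded in \cite{bps}:

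\medskip
\noindent\textbf{Conjecture.} \emph{A finite subset $A$ of a torsion-free group with $|A^2|\le 3|A|-4$ is contained in a progression with at most $2|A|-3$ terms.}
\medskip

Brailovsky and Freiman \cite{brailovsky} described the case of equality in Kemperman's inequality. Hamidoune, Llad\'o and Serra \cite{hls} went one step further by the isoperimetric method. With the same method, B\"or\"oczky, P\'alfy and Serra \cite{bps} reached the range $|A^2|\le 2|A|+c|A|^{1/6}$ for large sets, and $|A^2|\le 2|A|+c|A|^{1/3}$ in unique product groups. Freiman, Herzog, Longobardi and Maj \cite{fhlm} proved the conjecture for bi-orderable groups. Partial results for right-orderable groups may be found in \cite{mohan}. The structure theorem of Breuillard, Green and Tao \cite{bgt} applies to all groups, but it covers $A$ by a bounded number of cosets and so says nothing about small sets.

We connect the conjecture with zero divisors. Let $K$ be the field of rational functions over $\mathbb{Q}$ in indeterminates $\tau_{g,i}$, where $g\in G$ and $i\ge1$. Let $G$ act on $K$ by $g(\tau_{h,i})=\tau_{gh,i}$. The skew group ring $R_G$ consists of the finite sums $\sum\lambda_g g$ with $\lambda_g\in K$, multiplied by the rule $g\lambda=g(\lambda)g$. We say that $G$ has
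\begin{itemize}
\item \emph{property} (Z) if $R_G$ has no zero divisors,
\item \emph{property} (D) if $R_G$ embeds in a division ring.
\end{itemize}
Clearly (D) implies (Z), and (Z) implies that $G$ is torsion-free.

Our main result gives the whole range of the conjecture, with no condition on $|A|$, and identifies the groups that occur one step beyond it.

\begin{theorem}\label{main}
Let $A$ be a finite non-empty subset of a group with property {\rm (Z)}, and put $H=\subgp{A^{-1}A}$.
\begin{itemize}
\item[(i)] If $|A^2|\le 3|A|-3$, then $H$ is isomorphic to $\Z$, to $\Z^2$ or to the Klein bottle group, and $A\subset aH=Ha$ for every $a\in A$.
\item[(ii)] If $|A^2|\le 3|A|-4$, then there are $a\in A$ and $h\in H$ with $aha^{-1}\in\{h,h^{-1}\}$ such that
$$A\subset\{a,ah,\dots,ah^{|A^2|-|A|}\}.$$
\end{itemize}
\end{theorem}

Our second result concerns distinct factors. For torsion-free abelian groups, compare Ruzsa's inequality \cite{ruzsa}.

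\begin{theorem}\label{pairs}
Let $A,B$ be finite non-empty subsets of a group with property {\rm (D)}. Assume that $|B|\le|A|$ and
$$|AB|\le |A|+2|B|-3,$$
with strict inequality if $|A|=|B|$. Then there is a cyclic subgroup $H$ such that $A\subset aH$ and $B\subset Hb$ for all $a\in A$ and $b\in B$.
\end{theorem}

In particular, the $3k-4$ Theorem holds for $A^{-1}A$ in these groups (Corollary \ref{quotient}).

By Proposition \ref{classes}, property (Z) holds for every unique product group. Property (D) holds for the torsion-free groups that are elementary amenable (for instance virtually solvable), virtually compact special, or fundamental groups of compact $3$-manifolds. These include groups without unique products, such as Promislow's example \cite{promislow}, where arguments based on an extreme element are not available. The same proposition yields a statement about all torsion-free groups:

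\begin{corollary}\label{kaplansky}
If a torsion-free group $G$ contains a counterexample to the conclusion of Theorem \ref{main}, then the integral group ring of the torsion-free group $\Z^{(\mathbb N)}\wr G$ has zero divisors. Thus Kaplansky's zero divisor conjecture over $\Z$ implies Freiman's conjecture.
\end{corollary}

We do not settle Freiman's conjecture for groups lacking property (Z). Kaplansky's conjecture has recently been disproved in positive characteristic \cite{openai,ivanov}, but we know of no counterexample over $\Z$, and hence of no torsion-free group lacking (Z).

The bounds are sharp. Let $x,y$ be a basis of $\Z^2$, and put $A=\{1,x,\dots,x^{k-2},y\}$ and $B=\{1,x,\dots,x^{l-1}\}$, where $k\ge3$. Then $|A^2|=3k-3$ and $|AB|=k+2l-2$. The set $A=\{1,x,y\}$ has $|A^2|=3|A|-3$ in the Klein bottle group $\subgp{x,y\mid x^2=y^2}$, and $|A^2|=3|A|-2$ in the free group on $x,y$. Finally, if $aha^{-1}=h^{-1}$, then $A=\{a,ah,\dots,ah^{k-1}\}$ has $|A^2|=2k-1$. So the conjecture has to be read without the requirement, made in \cite{bps}, that the first term of a progression commute with its ratio.

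As in the isoperimetric method, we work with the function $|AX|-|X|$ and with sets that are minimal for an inequality. The new step is to attach to such a set $B$ a relation $\alpha_1\beta_1+\alpha_2\beta_2=0$ in $R_G$, with $\alpha_i$ supported on $A$ and $\beta_i$ on $B$. This relation plays the role of the Koszul relation in Castelnuovo's pencil trick. Property (Z) makes its translates independent, which leads to the second order inequality
$$|ABU|-2|BU|+|U|\le |A|-2$$
for every connected set $U$ (Proposition \ref{second}).

\section{Preliminaries}

We need the following known results.

\begin{theorem}\label{known}\leavevmode
\begin{itemize}
\item[(a)] {\rm (Kemperman \cite{kemperman})} Finite non-empty subsets of a torsion-free group satisfy $|AB|\ge|A|+|B|-1$.
\item[(b)] {\rm (Lev and Smeliansky \cite{lev})} If $I,I'\subset\{0,\dots,L\}$ both contain $0$ and $L$, and $\gcd(I)=1$, then
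$$|I+I'|\ge\min(L+|I'|,\ |I|+2|I'|-3).$$
\item[(c)] {\rm (Stallings \cite{stallings})} A finitely generated torsion-free group is cyclic, or has one end, or is a free product of two infinite groups.
\item[(d)] {\rm (Gromov \cite{gromov}, with the growth formula of \cite{bass})} A finitely generated group of at most quadratic growth is virtually $\Z^d$ with $d\le2$. If it is torsion-free and non-trivial, it is therefore $\Z$, $\Z^2$ or the Klein bottle group.
\end{itemize}
\end{theorem}

\begin{lemma}\label{cosets}
Let $A,B$ be finite subsets of a torsion-free group with $1\in A\cap B$. If $|AB|\le|A|+2|B|-3$, then $A\subset\subgp{B}$. If $|AB|\le 2|A|+|B|-3$, then $B\subset\subgp{A}$.
\end{lemma}

\begin{proof}
Put $A'=A\cap\subgp{B}$. If $A'\ne A$, then $A'B$ and $(A\setminus A')B$ are disjoint and non-empty. Kemperman's inequality then gives $|AB|\ge|A|+2|B|-2$. The second statement is symmetric.
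\end{proof}

Properties (Z) and (D) pass to subgroups, since $R_H$ is a subring of $R_G$ for every subgroup $H$ of $G$.

\begin{proposition}\label{classes}
Let $G$ be a torsion-free group.
\begin{itemize}
\item[(i)] If $G$ has unique products, or if the integral group ring of the restricted wreath product $\Z^{(\mathbb N)}\wr G$ has no zero divisors, then $G$ has property {\rm (Z)}.
\item[(ii)] If $G$ is elementary amenable, virtually compact special, or the fundamental group of a compact $3$-manifold, then $G$ has property {\rm (D)}.
\end{itemize}
\end{proposition}

\begin{proof}
Let $r,s\in R_G$ be non-zero. An element of $G$ with a unique expression as a product from their supports has a non-zero coefficient in $rs$. This settles the case of unique products.

Next, the integral group ring of $\Z^{(\mathbb N)}\wr G$ is the subring of $R_G$ formed by the elements with coefficients in $\Z[\tau_{g,i}^{\pm1}]$. It contains $\lambda r$ and $s\mu$ for suitable non-zero $\lambda,\mu\in K$. If it has no zero divisors, then $\lambda rs\mu\ne0$, and (i) follows.

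For the groups in (ii), every crossed product of $G$ with a division ring embeds in a division ring. This is proved in \cite{klm} for the first class and in \cite{fisher} for the other two.
\end{proof}

From now on we write $R=R_G$. For $X\subset G$, we denote by $[X]$ the set of elements of $R$ supported on $X$. It has $X$ as a basis, both as a left and as a right $K$-vector space, and $[X][Y]\subset[XY]$. The map $\lambda g\mapsto g^{-1}\lambda$ extends to an anti-automorphism $r\mapsto r^*$ of $R$ with $[X]^*=[X^{-1}]$. Hence each of our statements has a mirror image, in which left and right are exchanged.

The next lemma is a variant of the standard fact that $H^1(G,\Z G)=0$ for a group with one end.

\begin{lemma}\label{ends}
Let $G$ be a finitely generated group with one end, and let $D$ be a division ring containing $R$. Let $M$ be a left (resp.\ right) $R$-submodule of $D$ containing $R$. If $M/R$ has finite dimension over $K$, then $M=R$.
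\end{lemma}

\begin{proof}
By symmetry, we consider only left modules. Write $M=R\oplus E$, where $E$ is a finite-dimensional $K$-subspace. For $g\in G$ we have $M=R\oplus gE$. Let $P_g:M\to R$ be the corresponding projection, and write
$$P_g(w)=\sum_x c_w(g,x)\,x.$$
Observe that $P_{hg}(hw)=hP_g(w)$ for all $h\in G$.

Take a finite symmetric generating set $S$, and a finite set $\Omega$ such that $sE\subset[\Omega]+E$ for all $s\in S$. Then $gsE\subset[g\Omega]+gE$, so that $P_g(w)-P_{gs}(w)\in[g\Omega]$. Thus
$$c_w(gs,x)=c_w(g,x)\quad\text{unless}\quad g\in x\Omega^{-1}.$$
Delete $\Omega^{-1}$ from the Cayley graph with edges $\{g,gs\}$. Exactly one infinite component remains, and its complement $\Lambda$ in $G$ is finite. Hence $c_w(g,x)$ takes a single value $c_w(x)$ for all $g\notin x\Lambda$.

We have $c_w(x)=c_w(1,x)$ for $x\notin\Lambda^{-1}$, so $P(w)=\sum_x c_w(x)x$ belongs to $R$. The map $P:M\to R$ is $K$-linear, commutes with $G$ and is the identity on $R$. Its kernel is therefore an $R$-submodule of $D$ isomorphic to $M/R$. But $Rw$ has infinite dimension for every non-zero $w\in D$. Thus $M/R=0$.
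\end{proof}

\section{Rigid sets}\label{rigidsets}

In this section, $G$ is torsion-free and $A$ is a finite subset with
$$m=|A|-2\ge1.$$
All vector spaces are right $K$-spaces.

For $z\in G$, put $p_z=(\tau_{z^{-1},1},\dots,\tau_{z^{-1},m})\in K^m$. The coordinates of these vectors are distinct indeterminates, so any $m$ of the vectors form a basis of $K^m$. Define
$$\pi:R\to K^m,\qquad \pi\Big(\sum_z z\lambda_z\Big)=\sum_z p_z\lambda_z .$$
Since $p_{zg}=g^{-1}(p_z)$, we have $\pi(rg)=g^{-1}(\pi(r))$. Therefore $J=\ker\pi$ is a right ideal of codimension $m$. The space $W=J\cap[A]$ has dimension $2$, and we fix a basis $\alpha_1,\alpha_2$ of it. Then $\alpha_1x,\alpha_2x$ is a basis of $Wx=J\cap[Ax]$ for every $x\in G$.

For a non-empty set $X\subset G$, consider the linear map
$$[X]\times[X]\to J\cap[AX],\qquad (v_1,v_2)\mapsto\alpha_1v_1+\alpha_2v_2 .$$
Its image is $\sum_{x\in X}Wx$. We call $X$ \emph{rigid} if the map is onto. An element of the kernel will be called a \emph{stress} on $X$. We may also view a stress as a finitely supported family $w_x\in Wx$, $x\in X$, with $\sum w_x=0$. For finite $X$, the dimension $\nu(X)$ of the space of stresses satisfies
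\begin{equation}\label{count}
\nu(X)\ge 2|X|-|AX|+m,
\end{equation}
with equality if and only if $X$ is rigid.

A \emph{motion} of $X$ is a linear form $\varphi$ on $[AX]$ that vanishes on $Wx$ for all $x\in X$. Equivalently, for every $x\in X$ there is a linear form $\ell_x$ on $K^m$, necessarily unique, with
$$\varphi(z)=\ell_x(p_z)\quad\text{for all } z\in Ax.$$
By duality, $X$ is rigid if and only if $\ell_x$ is independent of $x$ for every motion. Hence a union of rigid sets is rigid whenever their intersection graph is connected. Also, right translates of rigid sets are rigid, because $J$ is a right ideal.

The following proposition is a form of Whiteley's theorem on liftings of generic pictures \cite{whiteley}. We give a direct proof.

\begin{proposition}\label{partition}
Every finite non-empty set $X$ has a partition into rigid sets $X_1,\dots,X_q$ such that each rigid subset of $X$ lies in one part, and
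$$\sum_{i=1}^q(|AX_i|-m)=2|X|-\nu(X)\le|AX|-m.$$
\end{proposition}

\begin{proof}
Let $(w_x)$ be a stress and let $\varphi$ be a motion. Fix a standard basis vector $e_j$ of $K^m$ and put $f(x)=\ell_x(e_j)$. We first show that $(w_xf(x))$ is also a stress.

Write $w_x=\sum_z z\,w_{x,z}$, where $w_{x,z}=0$ for $z\notin Ax$. Then
$$\sum_z p_zw_{x,z}=0\ \text{ for all }x,\qquad \sum_x w_{x,z}=0\ \text{ for all }z.$$
Take $y\in G$, and let $\delta$ be the partial derivative with respect to the $j$-th coordinate of $p_y$. Applying $\delta$ and then $\ell_x$ to the first equation, we get
$$f(x)w_{x,y}+\sum_{z\in AX}\varphi(z)\,\delta w_{x,z}=0.$$
Sum over $x$. The second equation gives $\sum_x\delta w_{x,z}=0$, so $\sum_x f(x)w_{x,y}=0$, as claimed.

We now use induction on $|X|$. If $X$ is rigid, take $q=1$. Otherwise, choose $\varphi$ and $j$ so that $f$ is not constant, and let $Y$ be a non-empty level set of $f$. The indicator function of $Y$ is a polynomial in $f$ over $K$. By the claim, the restriction of any stress to $Y$ is a stress. Hence $\nu(X)=\nu(Y)+\nu(X\setminus Y)$. Moreover $f$ is constant on rigid subsets, so each of them lies in $Y$ or in $X\setminus Y$. The partitions of these two sets together give the required partition. The last inequality is (\ref{count}).
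\end{proof}

By a \emph{circuit} of $A$, we mean a finite non-empty set $B$ that is minimal under inclusion subject to
\begin{equation}\label{circ}
|AB|\le|A|+2|B|-3.
\end{equation}
A circuit has at least two elements, and its right translates are circuits.

\begin{corollary}\label{circuit}
A circuit is rigid and carries a non-zero stress.
\end{corollary}

\begin{proof}
Condition (\ref{circ}) says that $2|B|-|AB|+m>0$, so $\nu(B)>0$. For the partition of $B$ given by Proposition \ref{partition}, we have $\nu(B)=\sum(2|X_i|-|AX_i|+m)$. Some part therefore satisfies (\ref{circ}), and it equals $B$ by minimality.
\end{proof}

Let $B$ be a circuit. Join two elements $u,v\in G$ if $Bu\cap Bv\ne\emptyset$. A non-empty set $U$ is \emph{$B$-connected} if it induces a connected subgraph. In that case $BU$ is rigid.

\begin{corollary}\label{exhaust}
Assume that $1\in A$, that $A$ generates $G$ and that $A$ has a circuit. Then every finite subset of $G$ lies in a finite rigid set. In particular, $J=\alpha_1R+\alpha_2R$.
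\end{corollary}

\begin{proof}
Take a circuit $B$ containing $1$. It generates $G$ by Lemma \ref{cosets}. Hence every finite set lies in a finite $B$-connected set $U$, and $U\subset BU$.
\end{proof}

\begin{proposition}\label{second}
Assume that $G$ has property {\rm (Z)}. Let $B$ be a circuit of $A$ and let $U$ be a finite $B$-connected set. Then
$$|ABU|-2|BU|+|U|\le |A|-2 .$$
\end{proposition}

\begin{proof}
Let $(\beta_1,\beta_2)$ be a non-zero stress on $B$. The linear map $r\mapsto(\beta_1r,\beta_2r)$ sends $[U]$ into the space of stresses on $BU$. It is injective, since $R$ has no zero divisors. As $BU$ is rigid, we obtain
$$|U|\le\nu(BU)=2|BU|-|ABU|+m.\qedhere$$
\end{proof}

\section{Distinct factors}

\begin{proof}[Proof of Theorem \ref{pairs}]
The hypotheses imply that
\begin{equation}\label{both}
|AB|\le|A|+2|B|-3\quad\text{and}\quad|AB|\le2|A|+|B|-4.
\end{equation}
Translating $A$ on the left and $B$ on the right, we may assume that $1\in A\cap B$. Then $\subgp{A}=\subgp{B}$ by Lemma \ref{cosets}, and it is enough to prove that $\subgp{A}$ is cyclic. Suppose that it is not.

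Replace $B$ by a circuit contained in it, translated so as to contain $1$. The hypotheses of the theorem still hold, since a proper subset of $B$ has fewer elements than $A$. So we again have (\ref{both}), and we may take $G=\subgp{A}=\subgp{B}$. As $G$ is not cyclic, $|A|\ge|B|\ge3$.

Let $D$ be a division ring containing $R$. We keep the notation of Section \ref{rigidsets}, and fix a non-zero stress $(\beta_1,\beta_2)$ on $B$. The solutions of one non-trivial linear equation in two unknowns form a line. Hence, for $d_1,d_2\in D$,
\begin{equation}\label{line}
d_1\beta_1+d_2\beta_2=0\ \Longrightarrow\ (d_1,d_2)=(d\alpha_1,d\alpha_2)\text{ for some }d\in D.
\end{equation}
By Corollary \ref{exhaust}, $J=\alpha_1R+\alpha_2R$.

\medskip
\textbf{Step} 1: $G$ has one end.

Otherwise $G=G_1*G_2$ with $G_1,G_2$ infinite, by Theorem \ref{known}(c). A right $R$-module is a right $K$-space with a semilinear action of $G$, and the actions of $G_1$ and $G_2$ may be prescribed independently.

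Put $E=R/J$ and $N=E\oplus D$, and choose a non-zero $K$-linear map $\xi:E\to D$. Let $G_1$ act diagonally on $N$. Let $G_2$ act by the conjugate of its diagonal action under $(e,d)\mapsto(e,d+\xi(e))$. Then $N$ is a right $R$-module, $D$ is a submodule and $N/D=E$. For $i=1,2$, the submodule $D$ has a $G_i$-stable complement $E_i$, where $E_1=E\oplus0$ and $E_2$ is the graph of $\xi$.

Take $w\in N$ mapping to the class of $1$ in $E$. The elements $w\alpha_1,w\alpha_2$ lie in $D$ and satisfy the equation in (\ref{line}). So for some $d\in D$, the element $w-d$ is annihilated by $\alpha_1$ and $\alpha_2$, and hence by $J$. Thus $F=(w-d)R$ is a finite-dimensional submodule mapping onto $E$.

The projection of $F$ to $D$ along $E_i$ is a finite-dimensional $G_i$-stable subspace. It must be zero, because for $0\ne d'\in D$ the infinitely many elements $d'g$, $g\in G_i$, are linearly independent. Hence $E_1=F=E_2$, contradicting $\xi\ne0$.

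\medskip
\textbf{Step} 2: The choice of a large set $X$.

Put $n=|B|-2$. Apply Section \ref{rigidsets} to $B^{-1}$ in place of $A$, and then apply the anti-automorphism $*$. We obtain non-zero elements $\gamma_1,\gamma_2\in[B]$. By a \emph{left stress} on a set $X$, we mean a pair $\rho=(\rho_1,\rho_2)\in[X]\times[X]$ with $\rho_1\gamma_1+\rho_2\gamma_2=0$. We call $X$ \emph{left rigid} if $X^{-1}$ is rigid with respect to $B^{-1}$. By (\ref{count}), the left $K$-dimension $\nu'(X)$ of the space of left stresses on a finite set $X$ satisfies
\begin{equation}\label{leftcount}
\nu'(X)\ge2|X|-|XB|+n,
\end{equation}
with equality if $X$ is left rigid.

Let $T_0$ be an arbitrary finite non-empty subset of $G$. By (\ref{both}), the set $A^{-1}$ contains a circuit of $B^{-1}$. So Corollary \ref{exhaust} gives a finite left rigid set $X_0\supset T_0A$. Among the finite sets $X\supset X_0$, choose one minimizing $|XB|-|X|$, and put
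$$T=\{t\in G: tA\subset X\}.$$
The set $T$ is finite and contains $T_0$.

We claim that $X$ is left rigid. Take the partition $X_1,\dots,X_q$ of $X$ given by the mirror image of Proposition \ref{partition}, with $X_0\subset X_1$. The choice of $X$ gives $|X_1B|\ge|XB|-|X\setminus X_1|$. Kemperman's inequality gives $|X_iB|-n\ge|X_i|+1$ for $i\ge2$. Therefore
$$|XB|-n\ \ge\ \sum_{i=1}^q(|X_iB|-n)\ \ge\ |XB|-n+(q-1),$$
and $q=1$.

\medskip
\textbf{Step} 3: Every element of $G\setminus X^{-1}$ lies in an infinite rigid subset of $G\setminus X^{-1}$.

Let $y\notin X$. There is a $v\in yB\setminus XB$, since otherwise $X\cup\{y\}$ would contradict the choice of $X$. Join $v',v''\in G\setminus XB$ if $v''\in v'B^{-1}B$, and let $V$ be the component of $v$ in this graph. The set $Y=VB^{-1}$ contains $y$, is disjoint from $X$, and satisfies $YB\subset V\cup XB$.

If $V$ were finite, Kemperman's inequality would give $|Y|>|V|$, and $X\cup Y$ would contradict the choice of $X$. Thus $V^{-1}$ is an infinite $B$-connected set, and $Y^{-1}=BV^{-1}$ is the required rigid set containing $y^{-1}$.

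\medskip
\textbf{Step} 4: We have
\begin{equation}\label{convex}
2|X|-|XB|\le|T|.
\end{equation}

Consider the left $K$-linear map
$$[X]\times[X]\to[XB],\qquad(d_1,d_2)\mapsto d_1\beta_1+d_2\beta_2 .$$
By (\ref{line}), an element of its kernel has the form $(d\alpha_1,d\alpha_2)$ with $d\in D$. It is enough to show that $d\in[T]$, for then the kernel has dimension at most $|T|$.

We have $dJ=d\alpha_1R+d\alpha_2R\subset R$. Thus $(R+dR)/R$ is a quotient of $R/J$, and has finite dimension. By Step 1 and Lemma \ref{ends}, $d\in R$. Write $d=\sum\lambda_tt$.

For $r\in R$, let $\varphi(r)$ be the coefficient of $1$ in $dr$. This form is right $K$-linear, and $\varphi(z)=\lambda_{z^{-1}}$ for $z\in G$. As $d\alpha_i\in[X]$, we have $\varphi(\alpha_ix)=0$ for all $x\notin X^{-1}$. So $\varphi$ defines a motion of $G\setminus X^{-1}$. Since $d$ has finite support, all but finitely many of the associated forms $\ell_x$ vanish. By Step 3, they all vanish.

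Now let $t\notin T$. There is an $a\in A$ with $x=(ta)^{-1}\notin X^{-1}$, and so
$$\lambda_t=\varphi(ax)=\ell_x(p_{ax})=0.$$
This proves (\ref{convex}).

\medskip
\textbf{Step} 5: The contradiction.

By (\ref{both}) and (\ref{leftcount}), $\nu'(A)\ge2|A|-|AB|+|B|-2\ge2$. Fix two $K$-independent left stresses $\rho,\rho'$ on $A$. They solve the same non-trivial linear equation over $D$, so $\rho'=s\rho$ for some $s\in D\setminus K$. The element $s$ does not depend on $T_0$.

The space $([T]+[T]s)\rho=[T]\rho+[T]\rho'$ consists of left stresses on $X$. Since $X$ is left rigid, (\ref{convex}) gives
\begin{equation}\label{almost}
\dim_K([T]+[T]s)\le2|X|-|XB|+n\le|T|+n.
\end{equation}
In particular, the image of $[T_0]s$ in $D/R$ has dimension at most $n$. As $T_0$ is arbitrary, $(R+Rs)/R$ has finite dimension. Lemma \ref{ends} now shows that $s\in R$.

Let $\Sigma$ be the support of $s$. It contains an element $g\ne1$, because $s\notin K$. By (\ref{almost}), the projections to $[G\setminus T]$ of the elements $ts$, $t\in T$, lie in the span of at most $n$ of these projections. The union of their supports is $T\Sigma\setminus T$. Therefore
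$$|Tg\setminus T|\le|T\Sigma\setminus T|\le n|\Sigma|.$$
Since $g$ has infinite order, every coset $t\subgp{g}$ meeting $T$ contains an element of $Tg\setminus T$. Hence $T_0$ meets at most $n|\Sigma|$ such cosets. As $T_0$ is arbitrary, $\subgp{g}$ has finite index in $G$. Thus $G$ has two ends, contradicting Step 1.
\end{proof}

\begin{corollary}\label{quotient}
Let $A$ be a finite non-empty subset of a group with property {\rm (D)}. If $|A^{-1}A|\le3|A|-4$, then
$$A\subset\{a,ha,\dots,h^{|A^{-1}A|-|A|}a\}$$
for some $a\in A$ and some group element $h$.
\end{corollary}

\begin{proof}
Theorem \ref{pairs}, applied to $A^{-1}$ and $A$, shows that $A$ lies in a right coset of a cyclic subgroup. So we may write $A=\{h^ia:i\in I\}$, where $\min I=0$ and $\gcd(I)=1$. Put $L=\max I$. By Theorem \ref{known}(b),
$$|A^{-1}A|=|I+(L-I)|\ge\min(L+|A|,\ 3|A|-3).$$
Hence $L\le|A^{-1}A|-|A|$.
\end{proof}

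\section{Equal factors}

When the factors are equal, Proposition \ref{second} can be iterated, and property (Z) is enough. For finite sets $S,X$, we write
$$\partial_S(X)=|SX|-|X|.$$
The next lemma restores connectivity after each iteration. It uses a minimal subset in the manner of Petridis \cite{petridis}.

\begin{lemma}\label{enlarge}
Let $B$ be a circuit of $A$ in a torsion-free group, and let $\varepsilon,M>0$. Let $X$ be a finite non-empty set with $\partial_B(X)\le\varepsilon|X|$. Then there is a $B$-connected set $U$ such that
$$\partial_B(U)\le\varepsilon|U|\quad\text{and}\quad M\le|U|\le\max(|X|,2M).$$
\end{lemma}

\begin{proof}
The function $f(Y)=|BY|-(1+\varepsilon)|Y|$ is submodular and invariant under right translations. Let $X_0$ be a minimal non-empty subset of $X$ with $f(X_0)\le0$. It is $B$-connected, because $f$ is additive over components. Moreover $f\ge0$ on its proper subsets, including the empty one. If $|X_0|\ge M$, take $U=X_0$.

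Assume that $|X_0|<M$. Let $U$ be any finite $B$-connected set with $f(U)\le0$. Since $B^{-1}B$ contains an element of infinite order, $U$ has a neighbour $v\notin U$. Choose a translate $X_0g$ containing $v$. Then $U\cup X_0g$ is $B$-connected, and
$$f(U\cup X_0g)\le f(U)+f(X_0g)-f(U\cap X_0g)\le0.$$
This operation adds at least one and fewer than $M$ elements. Start with $X_0$ and repeat it until the cardinality first reaches $M$.
\end{proof}

\begin{proposition}\label{growth}
Let $A$ be a subset of a group with property {\rm (Z)}, with $|A|=k\ge3$ and $|A^2|\le3k-3$. Then
$$|(A^{-1}A)^r|\le40k^2r^2\quad\text{for every integer }r\ge1.$$
\end{proposition}

\begin{proof}
Put $m=k-2$. The set $A$ satisfies (\ref{circ}), so it contains a circuit $B$. In particular, $\partial_B\le\partial_A$. By Proposition \ref{second},
\begin{equation}\label{step}
\partial_A(BU)\le\partial_B(U)+m
\end{equation}
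for every finite $B$-connected set $U$. We shall construct non-empty sets $X_j$, $j\ge1$, such that
\begin{equation}\label{folner}
\partial_A(X_j)\le\frac{2|X_j|}{j}\quad\text{and}\quad|X_j|\le k^2j(j+1).
\end{equation}

Choose $g\in B^{-1}B\setminus\{1\}$ and put $X_1=B\{1,g,\dots,g^{m-1}\}$. Then $|X_1|\le k^2$, and (\ref{step}) gives $\partial_A(X_1)\le|X_1|$.

Suppose that $X_j$ is constructed. Apply Lemma \ref{enlarge} to it, with $\varepsilon=2/j$ and $M=mj(j+1)/2$. We obtain a $B$-connected set $U$ for which $u=|U|$ and $t=\partial_B(U)$ satisfy
$$t\le\frac{2u}{j},\qquad (j+1)m\le\frac{2u}{j},\qquad u\le k^2j(j+1).$$
Put $X_{j+1}=BU$. Then
$$|X_{j+1}|=u+t\le\frac{j+2}{j}\,u\le k^2(j+1)(j+2).$$
Moreover, by (\ref{step}),
\begin{align*}
(j+1)\,\partial_A(X_{j+1})&\le 2t+(j-1)t+(j+1)m\\
&\le 2t+(j-1)\frac{2u}{j}+\frac{2u}{j}=2|X_{j+1}|.
\end{align*}
This proves (\ref{folner}).

We conclude by the averaging argument of Coulhon and Saloff-Coste \cite{coulhon}. Put $X=X_{4r}$. For $a,a'\in A$, we have
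$$|a^{-1}a'X\setminus X|=|a'X\setminus aX|\le\partial_A(X)\le\frac{|X|}{2r}.$$
The function $g\mapsto|gX\setminus X|$ is subadditive. Hence $|gX\cap X|\ge|X|/2$ for all $g\in(A^{-1}A)^r$. Since $\sum_{g\in G}|gX\cap X|=|X|^2$, it follows that
$$|(A^{-1}A)^r|\le2|X|\le8k^2r(4r+1)\le40k^2r^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $k=|A|$ and assume that $|A^2|\le3k-3$, so that $k\ge2$. For $a\in A$, put $A_1=a^{-1}A$ and $A_2=Aa^{-1}$. Both sets contain $1$, and $|A_1A_2|=|A^2|$. By Lemma \ref{cosets},
$$H=\subgp{A_1}=\subgp{A_2}=aHa^{-1}.$$
Thus $A\subset aH=Ha$. If $k=2$, then $H$ is infinite cyclic. If $k\ge3$, then $H$ has at most quadratic growth by Proposition \ref{growth}. Now (i) follows from Theorem \ref{known}(d).

Assume next that $|A^2|\le3k-4$. By (i), $H$ is torsion-free and solvable, so it has property (D) by Proposition \ref{classes}. Theorem \ref{pairs}, applied to $A_1$ and $A_2$ in $H$, shows that $H=\subgp{h}$ for some $h$. Since $A$ normalizes $H$, we have $aha^{-1}\in\{h,h^{-1}\}$ for every $a\in A$.

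Choose $a$ so that $A=\{ah^i:i\in I\}$ with $\min I=0$. Then $\gcd(I)=1$. Put $L=\max I$. If $a$ commutes with $h$, then $|A^2|=|I+I|$. Otherwise $ah^iah^j=a^2h^{j-i}$, and $|A^2|=|I+(L-I)|$. In both cases, Theorem \ref{known}(b) gives
$$|A^2|\ge\min(L+k,\ 3k-3).$$
Hence $L\le|A^2|-k$, which proves (ii).
\end{proof}

Corollary \ref{kaplansky} now follows from Theorem \ref{main} and Proposition \ref{classes}(i).

\end{document}
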